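\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amstext,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\hL}{\widehat L}

\title[Unique ergodicity and its failure in higher dimension]{Unique ergodicity and its failure for foliations by Riemann surfaces in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Forn\ae ss and Sibony, a generic foliation of $\P^2$ directs exactly one positive $\ddc$-closed current of mass $1$. We prove that this fails on $\P^n$ for all $n\geq 5$ and all degrees $d\geq 2$: an open set of foliations have several such currents, each governing an open set of leaves. We also prove that, for all $n\geq 3$ and $d\geq 2$, the current is unique on another open set of foliations. In both open sets, no leaf is dense.
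\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020}: 37F75, 37A, 32U40.

\section{Introduction}

The distribution of the leaves of a foliation by Riemann surfaces is described by its {\it harmonic currents}, that is, the non-zero directed positive $\ddc$-closed currents of bi-dimension $(1,1)$. They exist as soon as the singular set is finite \cite{BS}. The basic question is whether there is only one of them, up to a constant.

Consider foliations of degree $d\geq 2$ on $\P^n$. By Lins Neto and Soares \cite{LS}, there is a dense open set of foliations with finitely many singularities, all hyperbolic, and with no invariant algebraic curve. We call its elements {\it generic}. A generic foliation directs no positive closed current \cite{Br}, and its leaves are covered by the unit disc $\D$. Let $\phi_a:\D\to L$ be a universal covering of a leaf with $\phi_a(0)=a$, and put
$$\tau_{a,r}:=(\phi_a)_*\Big(\log^+\frac{r}{|z|}\,[\D]\Big)\quad\text{for}\quad 0<r<1.$$
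We say that $L$ is {\it equidistributed with respect to} $T$ if, for all $a\in L$, the currents $\tau_{a,r}/\|\tau_{a,r}\|$ converge to $T$ as $r\to1$.

Forn\ae ss and Sibony \cite{FS2} proved that a generic foliation of $\P^2$ has a unique harmonic current of mass $1$. Dinh, Nguy\^en and Sibony \cite{DNS3} extended this to compact K\"ahler surfaces. Both proofs intersect two harmonic currents, which is only possible in dimension $2$. We know of no published result which decides the question on an open set of foliations of $\P^n$ with $n\geq3$. Our main theorems show that both answers occur on open sets.

\begin{theorem}\label{many}
Let $n\geq 5$ and $d\geq 2$. Put $k:=\lfloor (n-2)/3\rfloor$ and $m:=(d-1)^k+k\geq 2$. There is a non-empty open set of generic foliations of degree $d$ on $\P^n$ with the following properties. Each of them has $m$ harmonic currents $T_1,\ldots,T_m$ of mass $1$ with pairwise disjoint supports. For each $j$, there is a non-empty open set whose leaves are all equidistributed with respect to $T_j$. No leaf is dense.
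\end{theorem}

\begin{theorem}\label{one}
Let $n\geq 3$ and $d\geq 2$. There is a non-empty open set of generic foliations of degree $d$ on $\P^n$ each of which has a unique harmonic current $T$ of mass $1$. All leaves are equidistributed with respect to $T$, and no leaf is dense.
\end{theorem}

For example, on $\P^5$, every generic foliation close to the one defined by
$$\dot x_i=x_{i+1}^d,\qquad \dot y_i=\frac{d\,x_{i+1}^{d-1}y_{i+1}-y_{i+1}^d}{d-1}\qquad (i\in\mathbb Z/3\mathbb Z)$$
has at least $d$ harmonic currents with disjoint supports. Whether uniqueness can fail on an open set when $n=3$ or $4$ is not settled here.

It has been conjectured that generic foliations of $\P^n$ have dense leaves, see the introductions of \cite{FS2,DS3}. Loray and Rebelo \cite{LR} found open sets where this is true. For $n=2$, the conjecture was disproved by Alvarez and Deroin \cite{AD} in degree $2$ and by Gehlawat \cite{Ge} in every degree, by showing that the Jouanolou foliation is structurally stable. Theorem \ref{one} disproves it in all the remaining cases.

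We borrow from \cite{AD,Ge} the gradient flow of a norm along the leaves of the Jouanolou foliation. We use it to build, near a plane in $\P^n$, a region which traps an open set of leaves and survives perturbation, although the plane does not remain invariant. The main work is to show that this region carries only one harmonic current. The principle that transverse contraction should give uniqueness comes from Deroin and Kleptsyn \cite{DK}, who treated non-singular transversely conformal laminations. In the presence of singularities, Lyapunov exponents are defined by means of a rate of decay for the mass of the current near the singular points \cite{Ng}, and Dinh and Wu \cite{DW} showed that no such rate holds locally. We therefore avoid Lyapunov exponents and mass estimates. Instead, we compare nearby leaves by quasiconformal maps which turn out to be conformal at almost every point at infinity.

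The trapping regions are built in Section \ref{trap}. Section \ref{comp} contains the comparison of nearby leaves. The two theorems are proved in Section \ref{proofs}.

We denote by $\pi:\C^{n+1}\setminus\{0\}\to\P^n$ the projection, by $\omega$ the Fubini-Study form and by $g_P$ the Poincar\'e metric of the leaves, or its area form. The mass of $T$ is $\|T\|=\langle T,\omega\rangle$. We write $A\lesssim B$ when $A$ is at most a constant times $B$, and $A\simeq B$ when also $B\lesssim A$. The letter $c$ denotes small positive constants.

\section{Construction of trapping regions}\label{trap}

We will use four standard facts on foliations of degree $d\geq2$ with non-degenerate singularities.

\begin{itemize}
\item[(F1)] The leaves are hyperbolic and $\omega\lesssim g_P$ on them, see \cite{Gl,LN,DNS2}.
\item[(F2)] As $r\to1$, the mass $\|\tau_{a,r}\|$ tends to infinity and the cluster values of $\tau_{a,r}/\|\tau_{a,r}\|$ are harmonic currents, see \cite{FS1,DS2}. So the closure of every leaf supports a harmonic current.
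\item[(F3)] A harmonic current $T$ has no mass on points. In a flow box it is an integral $\int h_\alpha[V_\alpha]d\vartheta(\alpha)$ of plaques with positive harmonic weights $h_\alpha$, see \cite{BS,DNS1}. So its support is invariant and contains a leaf. This support cannot lie in a disjoint union of open subsets of affine charts, since $\omega$ is $\ddc$-exact on such a union.
\item[(F4)] For $r\geq1/2$, we have
$$\int\tau_{a,r}\,d(T\wedge g_P)(a)=M_rT\quad\text{with}\quad M_r:=\int_\D\log^+\frac r{|z|}\,g_P\simeq\log\frac1{1-r}.$$
Indeed, on the universal covering of a leaf, the kernel defining $\tau_{a,r}$ depends only on the hyperbolic distance. So the identity follows from Fubini's theorem and the mean value property of the $h_\alpha$, see \cite[Section 7]{DNS1}. All terms are positive, so $T\wedge g_P$ need not be finite.
\end{itemize}

\begin{lemma}\label{lattice}
For a generic foliation, a harmonic current has no mass on any leaf. If $T_1\neq T_2$ are harmonic currents of mass $1$, there are harmonic currents $T_1'\leq T_1$ and $T_2'\leq T_2$ which are mutually singular.
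\end{lemma}

\begin{proof}
Let $S$ be a positive current, bounded above by a harmonic current, whose weights on the plaques are superharmonic. Then $\ddc S\leq 0$ outside the singular points, hence everywhere by the extension theorem in \cite{DS1}. Since $\langle\ddc S,1\rangle=0$, the current $S$ is $\ddc$-closed and its weights are harmonic.

Suppose that the restriction of a harmonic current to a leaf $L$ is $h[L]\neq0$. Taking $S=\min(h,\lambda)[L]$ for all $\lambda>0$, we see that $h$ is constant. So $[L]$ has finite mass and extends to a directed positive closed current, which is impossible.

For the second assertion, write $T_1$ and $T_2$ in each flow box with the same transverse measure. Let $S$ be given by the minimum of the two weights and take $T_i':=T_i-S$. These currents are non-zero because $T_1$ and $T_2$ are distinct and have the same mass.
\end{proof}

A foliation $\F_V$ of degree $d$ is defined by a homogeneous polynomial vector field $V$ of degree $d$ on $\C^{n+1}$. The map $V\mapsto\F_V$ is open, and we say that $V$ is generic when $\F_V$ is. A complex orbit $\hL$ of $V$ above a leaf $L$ is a covering of $L$. It carries a complex time $t$, locally defined up to an additive constant.

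The Jouanolou foliation $\J$ of $\P^2$ is defined by
$$J(x):=(x_2^d,x_3^d,x_1^d).$$
Its singularities are hyperbolic and it has no invariant algebraic curve \cite{Jo}. So it has a unique harmonic current of mass $1$ \cite{FS2}.

The next lemma is not new. It is the key step of \cite{AD} for $d=2$, and of \cite{Ge}, where the exponent $d+1$ appears, for all $d$. We include a short proof of the form we need.

\begin{lemma}\label{height}
There is a smooth function $u$ on $\C^3\setminus\{0\}$, with $u(\lambda x)=u(x)+\log|\lambda|$, whose critical points on the orbits of $J$ are all non-degenerate minima.
\end{lemma}

\begin{proof}
Consider the $\mathscr C^2$ function $N:=\sum|x_i|^{d+1}$, with indices modulo $3$. When $x_1x_2x_3\neq0$, put $a_i:=x_{i+1}^d/x_i$ and $b_i:=|x_i|^{d+1}a_i$. Along an orbit, we have
$$\partial_tN=\frac{d+1}2\sum b_i,\qquad \partial_t\partial_{\bar t}N=\frac{d+1}4H_1,\qquad\partial_t^2N=\frac{d+1}4H_2,$$
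where
$$H_1:=(d+1)\sum|a_ib_i|\quad\text{and}\quad H_2:=\sum b_i\big((d-1)a_i+2d\,a_{i+1}\big).$$
The Hessian is positive definite if and only if $|H_2|<H_1$.

Assume that $\sum b_i=0$. Then $H_2=dS-\sum a_ib_i$ with $S:=\sum a_i(b_{i-1}-b_{i+1})$. So it is enough to show that $|S|<S':=\sum|a_ib_i|$. We may assume $|x_1x_2x_3|=1$. With $l_i:=|b_i|$ and $q:=1+1/d\leq3/2$, we have $a_i=l_{i+1}^qb_i$, and hence
$$S=\sum l_i^q(b_i^2-b_{i+1}^2)\quad\text{and}\quad S'=\sum l_i^2l_{i+1}^q.$$
By cyclic symmetry, assume that $l_1$ is the smallest side of the triangle $(b_1,b_2,b_3)$. Write
\begin{align*}
S&=(l_2^q-l_1^q)(b_2^2-b_1^2)+(l_3^q-l_2^q)(b_3^2-b_1^2)\quad\text{if } l_2\leq l_3,\\
S&=(l_3^q-l_1^q)(b_2^2-b_1^2)+(l_2^q-l_3^q)(b_2^2-b_3^2)\quad\text{if } l_3\leq l_2.
\end{align*}
We have $|b_2^2-b_1^2|\leq l_1^2+l_2^2$, $|b_3^2-b_1^2|\leq l_2(l_1+l_3)$ and $|b_2^2-b_3^2|\leq l_1(l_2+l_3)$. With $\Lambda:=\sum l_i^2$, the difference $S'-|S|$ is therefore at least
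$$l_1^q\Lambda-(l_3^q-l_2^q)l_2(l_1+l_3-l_2),\quad\text{respectively}\quad l_1^q\Lambda-(l_2^q-l_3^q)l_1(l_2+l_3-l_1).$$
Let $l\leq l'$ be the two other sides and $e:=l'-l\leq l_1$. By the triangle inequality, the subtracted term is in both cases at most
$$2l_1l(l'^q-l^q)\leq 2q\,l_1^q\,l\,e\,(l'/l_1)^{q-1}\leq 3\,l_1^q\,l\sqrt{el'}.$$
Since $\Lambda\geq e^2+l^2+l'^2=2l^2+2el'\geq 4l\sqrt{el'}$, we get $S'-|S|\geq l_1^q\Lambda/4>0$.

As $|b_i|=|x_ix_{i+1}|^d$, the other critical points of $N$ lie on the coordinate axes. At a point $(1,x_2,x_3)$ close to $(1,0,0)$, we have
$$H_1-|H_2|\geq 2|a_3b_3|-2d\sum|b_ia_{i+1}|\geq|x_3|^{d-1}\big(2-6d|x_2|^{d-1}\big)\geq0.$$
So $N$ is convex in $t$ near the axes, where $\|x\|^{d+1}$ is strictly convex in $t$. By compactness, for small $\varepsilon>0$, all critical points of $N+\varepsilon\|x\|^{d+1}$ are non-degenerate minima. This property is $\mathscr C^2$-open. We take for $u$ a smooth approximation of $\frac1{d+1}\log(N+\varepsilon\|x\|^{d+1})$ with the same homogeneity.
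\end{proof}

On the orbits we use the metric $g:=e^{2(d-1)u}|dt|^2$, which is invariant under dilations. The function $\kappa:=|\nabla u|_g^2$, computed on the orbits of $J$, descends to a smooth function on $\P^2$. It is positive at the singular points of $\J$. It vanishes somewhere, since $\partial_tu$ is a smooth section of $\mathcal O(d-1)$.

Fix a critical point $b$ of $u$ and a small closed disc $\Delta$ around $b$ in its orbit, bounded by a regular level curve of $u$. The derivative of $\kappa$ along $\nabla u$ is $2\,{\rm Hess}\,u(\nabla u,\nabla u)$. By Lemma \ref{height}, we can fix $\varepsilon>0$ such that this derivative is positive on $\{0<\kappa\leq2\varepsilon\}$, and such that $\kappa>2\varepsilon$ on $\partial\Delta$ and at the singular points.

We say that a field $V^0$ on $\C^{n+1}$ is {\it adapted to a plane} $P\subset\P^n$ if there are linear coordinates $(x,y)\in\C^3\times\C^{n-2}$ with $P=\{y=0\}$ and
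$$V^0(x,y)=(J(x),0)+O(\|y\|^2).$$
Fix such a $V^0$. We regard $u$ and $\kappa$ as functions of $(x,y)$ independent of $y$, and define $g$ on the orbits of any $V$ by the same formula. Put
$$\rho:=\|y\|^2e^{-2u}\quad\text{and}\quad C:=\{\kappa\geq\varepsilon,\ \rho\leq\eta\}\subset\P^n,$$
where $\eta>0$ is small. The compact set $C$ is our trapping region.

Let $p\in P$ be a singular point of $\J$. Choose a lift $\hat p$ with $J(\hat p)=\hat p$ and a linear form $\ell_p(x)$ with $\ell_p(\hat p)=1$. The field $\ell_p^{1-d}V$ descends to a holomorphic field $v_p$ near $p$. For $V=V^0$, its eigenvalues at $p$ are $de^{\pm2\pi i/3}-1$ and $-1$, all with negative real part. So there is a small ball $B_p$ centered at $p$, for a suitable Hermitian norm, such that the real flow of $v_p$ contracts distances exponentially in $3B_p$.

Let $0\leq\chi_p\leq1$ be a cut-off function supported in $3B_p$ and equal to $1$ on $2B_p$. For $V$ close to $V^0$, define
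$$W:=\sum_p\chi_p\,\ell_p^{1-d}V+\Big(1-\sum_p\chi_p\Big)\nabla u,$$
where $\nabla u$ is the gradient on the orbits of $V$. We regard $W$ as a real vector field. Its flow $\psi_s$ preserves each orbit of $V$ and commutes with dilations, so it also acts on $\P^n$ near $P$. Put $X:=C\setminus\bigcup B_p$.

\begin{lemma}\label{flow}
Choose first the balls and then $\eta$ small enough. For $V$ close enough to $V^0$, the following properties hold with constants independent of $V$.
\begin{enumerate}
\item We have $\psi_s(C)\subset C$ for $s\geq0$. Moreover, $Wu\simeq1$ and $|W|_g\lesssim1$ on $C$.
\item The flow enters $B_p$ and $2B_p$ transversally. In $2B_p$, it is holomorphic and converges exponentially fast to the unique zero of $v_p$.
\item The set $X$ contains no singular point. The holonomy along a flow line of duration $s$ contained in $X$ has derivative $O(e^{-cs})$.
\end{enumerate}
For $V=V^0$, we also have $W\rho\leq-c\rho$ on $C$.
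\end{lemma}

\begin{proof}
Take first $V=V^0$. On $P\cap C$, the function $Wu$ equals $\kappa$ outside the balls $3B_p$. Inside them, it is a convex combination of $\kappa$ and of a function close to $1$. So it is positive. On $P\cap\{\kappa=\varepsilon\}$, we have $W\kappa>0$. Since $V^0$ is adapted,
$$W\rho=-2\rho\,Wu+O(\rho^{3/2}).$$
So for $\eta$ small, $W\rho\leq-c\rho$ on $C$ and $W$ points strictly inward along $\partial C$. This gives (1). Property (2) follows from the choice of $B_p$.

Along $P$, the variational equation of $V^0$ for a vector $(\xi,\xi')\in\C^3\times\C^{n-2}$ is $\dot\xi=DJ(x)\xi$, $\dot\xi'=0$. As $J$ has zero divergence, $\det(x,J(x),\xi)$ is constant. The expression
$$e^{-2(d+2)u}|\det(x,J(x),\xi)|^2+e^{-2u}\|\xi'\|^2$$
defines a Hermitian metric on the normal bundle of the foliation over $P\cap X$. Its logarithmic derivative along the flow is at most $-2Wu<0$. Extend this metric smoothly. The derivative stays negative on $X$ when $\eta$ is small, which gives (3).

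Properties (1)--(3) come from strict inequalities on compact sets, so they persist for $V$ close to $V^0$.
\end{proof}

\begin{lemma}\label{trapped}
There is a neighborhood $O$ of $\pi(b)$ in $\P^n$ such that, for $V$ close to $V^0$, every leaf $L$ meeting $O$ has the following properties.
\begin{enumerate}
\item $L$ lies in $C$, except for a relatively compact part of $L$ close to $\pi(\Delta)$.
\item An orbit $\hL$ above $L$ is biholomorphic to $\D$. On it, $u$ is proper and bounded below, and $t$ is a bounded holomorphic function.
\item In a coordinate $z\in\D$ on $\hL$, we have $\log\frac1{1-|z|}\lesssim1+u(z)-\min u$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a dilation, $\hL$ passes close to $b$. It contains a closed disc $\Delta'$ close to $\Delta$, bounded by a regular level curve of $u$ whose projection lies in $C$. The union of $\Delta'$ and of the forward flow lines of $\partial\Delta'$ is an open subset of $\hL$ homeomorphic to a plane. By Lemma \ref{flow}(1), $u$ is proper on this set. So the set is closed and equals $\hL$. This gives (1).

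Along these flow lines, $|dt/ds|\lesssim e^{-(d-1)u}\lesssim e^{-cs}$. Hence $t$ is bounded and (2) follows.

By homogeneity, the complex flow of $V$ from a point of $\hL$ is defined for times of modulus at most $ce^{-(d-1)u}$. So $g_P\lesssim g$ by the Schwarz lemma. A flow line of duration $s$ has $g$-length $O(s)$ and increases $u$ by at least $cs$. This gives (3).
\end{proof}

For a point $\zeta$ above $C$, choose a local determination of $t$, continue it along the flow line, and put
$$t_\infty(\zeta):=\lim_{s\to\infty}t(\psi_s(\zeta)).$$
As in the last proof, the convergence is exponential. So $t_\infty-t$ is a well-defined function, continuous in $\zeta$ and $V$, and $|t_\infty-t|\lesssim e^{-(d-1)u}$.

\begin{lemma}\label{arc}
For $V=V^0$, there is a compact arc $I_*$ in a level curve of $u$ on an orbit of $J$ such that $\pi(I_*)$ lies in the interior of $X$, the values of $t_\infty$ at the two ends of $I_*$ are different, and one end $x_*$ of $\pi(I_*)$ lies in the closure of every leaf of $\J$.
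\end{lemma}

\begin{proof}
Let $\mathcal M$ be the support of the harmonic current of $\J$. By (F2) and uniqueness, $\mathcal M$ lies in the closure of every leaf. Apply Lemma \ref{trapped}(1) with $n=2$, $V=J$ and $2\varepsilon$ in place of $\varepsilon$. Together with (F2), it gives $\kappa\geq2\varepsilon$ on $\mathcal M$. So $\mathcal M$ lies in the interior of $C$.

Let $\hL$ be an orbit above a leaf in $\mathcal M$, and suppose that $t_\infty$ is locally constant on $\hL$. Then $\sigma:=t_\infty-t$ is holomorphic, $d\sigma=-dt$ and $|d\sigma/\sigma|^2\gtrsim g$. Since $g$ is complete, $|d\sigma/\sigma|^2$ is a complete flat metric on $\hL\setminus\{\sigma=0\}$. This surface is then covered by $\C$, contradicting (F1).

So there is a point near which $t_\infty$ is not constant. As $t_\infty$ is constant on flow lines, all points of its flow line have this property. Going backward, we find such a point outside the closed balls $\overline B_p$. A suitable short level arc issued from it has the required properties.
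\end{proof}

\begin{lemma}\label{meet}
Let $U$ be a neighborhood of $x_*$. If $V$ is generic and close enough to $V^0$, the support of every harmonic current supported in $C$ meets $U$.
\end{lemma}

\begin{proof}
Otherwise, there are $V_j\to V^0$ and supports $K_j\subset C$ disjoint from $U$. By (F3), each $K_j$ meets $X$. A Hausdorff limit $K\subset C$ of a subsequence therefore contains a leaf of $\F_{V^0}$. On this leaf, $\rho$ is bounded and grows exponentially under the backward flow, so it vanishes. Hence $K$ contains a leaf of $\J$, and so $x_*\in K$. This is a contradiction.
\end{proof}

\section{Comparison of nearby leaves and some estimates}\label{comp}

Fix a small open neighborhood $U$ of $x_*$, and then a generic $V$ close enough to $V^0$. Fix also a leaf $L$ as in Lemma \ref{trapped} and identify $\hL$ with $\D$.

By (F2), the closure of $L$ supports a harmonic current supported in $C$. So $L$ meets $U$ by Lemma \ref{meet}. By continuity, $\hL$ contains a level arc $I$ of $u$ such that $\pi(I)$ is close to $\pi(I_*)$, starts at a point $x'\in U$, and $t_\infty$ takes different values at the two ends of $I$. Define the sector
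$$\Sigma:=\bigcup_{s\geq0}\psi_s(I)\subset\D\quad\text{and its part}\quad\Sigma_X:=\Sigma\cap\pi^{-1}(X).$$
A point of $\Sigma$ is written uniquely as $\psi_s(z_0)$ with $z_0\in I$. Its flow line first spends some time $w$ in $X$, and then the time $s-w$ in one of the balls $B_p$. We regard $s$ and $w$ as functions on $\Sigma$. They agree on $\Sigma_X$.

\begin{lemma}\label{lens}
There is a small disc $D_0$, centered on $\partial\D$, such that $D:=D_0\cap\D$ is contained in $\Sigma$.
\end{lemma}

\begin{proof}
Each flow line tends to $\partial\D$, and the non-constant bounded holomorphic function $t$ has a limit along it. By Koebe's lemma, such a function cannot tend to a constant along arcs which approach $\partial\D$ and have diameter bounded below. So the flow line converges to a point of $\partial\D$. By Lindel\"of's theorem, two flow lines with different limits of $t$ converge to different points. Hence the boundary of $\Sigma$ in $\D$ is a crosscut with distinct ends, and $\Sigma$ is one of its two sides.
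\end{proof}

The next estimate replaces the mass estimates near the singular points.

\begin{lemma}\label{integral}
For every $c>0$, we have $\displaystyle\int_\Sigma e^{-cw}(1-|z|)\,g_P<\infty$.
\end{lemma}

\begin{proof}
A point with $s>w$ projects at distance $O(e^{-c'(s-w)})$ from the zero of $v_p$, for some $c'>0$. By Gronwall's lemma, its complex flow under $v_p$ stays in $2B_p$ for times in a disc of radius $\simeq1+s-w$. The time of $v_p$ defines a flat metric comparable with $g$. So the Schwarz lemma gives
\begin{equation}\label{poincare}
g_P\lesssim(1+s-w)^{-2}g\quad\text{on }\Sigma.
\end{equation}

Let $j\geq1$. The derivative of the flow grows at most exponentially in $X$, and the flow is a translation for the flat metric in $B_p$. So there is a constant $M$ such that, on $\{w\leq j\}$, the Jacobian of $(z_0,s)\mapsto\psi_s(z_0)$ with respect to $g$ is $O(e^{Mj})$. By \eqref{poincare}, the set $\{w\leq j,\ s-w\geq e^{Mj}\}$ has Poincar\'e area $O(1)$.

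Integrating \eqref{poincare} along flow lines, we see that the rest of $\{w\leq j\}$ lies within Poincar\'e distance $O(j)$ from $0$. The integral of $(1-|z|)g_P$ on such a ball is $O(j)$. Hence
$$\int_{\{w\leq j\}}(1-|z|)\,g_P\lesssim j.$$
We conclude by summing these estimates with the weights $e^{-cj}$.
\end{proof}

For $x\in X$, let $H_x$ be the projective hyperplane through $x$ orthogonal to the leaf. Let $\mathbb A$ be a small open ball in $H_{x'}$ centered at $x'$, and let $L_\alpha$ be the leaf through $\alpha\in\mathbb A$. The radius $\delta$ of $\mathbb A$ in the next lemma does not depend on $U$ or $V$. We can therefore assume that every leaf meeting $U$ is one of the $L_\alpha$.

\begin{lemma}\label{tube}
For $\delta$ small, there are locally Lipschitz maps $\Phi_\alpha:\Sigma\to L_\alpha$, $\alpha\in\mathbb A$, with the following properties.
\begin{enumerate}
\item The map $(\alpha,z)\mapsto\Phi_\alpha(z)$ is a local diffeomorphism when $z$ is interior to $\Sigma_X$.
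\item On $\Sigma_X$, we have $\dist(\Phi_\alpha,\pi)\lesssim e^{-cs}$ and $\Phi_\alpha^*\omega\geq\frac12\pi^*\omega$.
\item On $\Sigma$, the Beltrami coefficient of $\Phi_\alpha$ has modulus at most $\frac12e^{-cw}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\pi(I)$ to $L_\alpha$ along the hyperplanes $H_x$, starting from $\alpha$. Then lift each flow line in the same way, as long as it stays in $X$. By Lemma \ref{flow}(3), the holonomy along flow lines in $X$ of a fixed large duration is a uniform contraction on transversal balls of a fixed radius. So for $\delta$ small the lifts exist and stay at distance $O(\delta e^{-cs})$.

This defines $\Phi_\alpha$ on $\Sigma_X$ and gives (1). Locally, $\Phi_\alpha$ is the projection between two plaques along the $H_x$, which depends smoothly on the second plaque. So $\Phi_\alpha$ is $O(\delta e^{-cs})$-close to $\pi$ in $\mathscr C^1$-norm. This gives (2), and also (3) on $\Sigma_X$.

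If $\pi(z)\in\partial B_p$, then $\Phi_\alpha(z)\in2B_p$, and we put
$$\Phi_\alpha(\psi_\sigma(z)):=\psi_\sigma(\Phi_\alpha(z))\quad\text{for}\quad\sigma\geq0.$$
At $z$, the differential of this extension agrees with the previous one along the curve $\pi^{-1}(\partial B_p)$, and it sends $W$ to $W(\Phi_\alpha(z))$. The angle between $W$ and this curve is bounded below. So this differential is still $O(\delta e^{-cw})$-close to that of $\pi$. Since $\psi_\sigma$ is holomorphic in $2B_p$, the modulus of the Beltrami coefficient is constant along the rest of the flow line. This proves (3).
\end{proof}

\section{Proof of the main theorems}\label{proofs}

We keep the setting of Section \ref{comp}. We will use the Teichm\"uller-Wittich-Belinskii theorem \cite[Chapter V, \S6]{LV}: if $f$ is quasiconformal near $\xi\in\C$, with Beltrami coefficient $\mu$, and if $|\mu(z)|/|z-\xi|^2$ is integrable near $\xi$, then $f$ has a non-zero complex derivative at $\xi$.

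\begin{proposition}\label{common}
There is a non-zero positive measure $\nu$ on $\P^n$ which is absolutely continuous with respect to $T\wedge\omega$ for every harmonic current $T$ whose support meets $U$.
\end{proposition}

\begin{proof}
Let $\varphi:\D\to D$ be a Riemann map and let $A\subset\partial\D$ be the open arc which corresponds to $D_0\cap\partial\D$. The map $\varphi$ extends conformally across $\partial\D$, except at the two ends of $A$. Put $\beta:=\pi\circ\varphi$ and $R:=\log\frac1{1-r}$ for $r\geq1/2$. For a Borel set $E\subset\partial\D$, define a measure $\nu_r^E$ on $\P^n$ by
$$\langle\nu_r^E,\chi\rangle:=\frac1R\int_{\{z/|z|\in E,\ \varphi(z)\in\Sigma_X\}}\log^+\frac r{|z|}\ \beta^*(\chi\omega).$$
We write $\nu_r$ when $E=\partial\D$. By (F1) and the Schwarz lemma,
\begin{equation}\label{mass}
\|\nu_r^E\|\lesssim{\rm length}(E).
\end{equation}
Moreover, $\|\nu_r^E\|\to0$ as $r\to1$ if $E$ is compact and disjoint from $\overline A$.

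We first bound $\|\nu_r\|$ from below. Put $\tilde u:=u+\sum\chi_p(\log|\ell_p|-u)$. Then $\tilde u-u$ is bounded, and $\ddc\tilde u$ descends to a smooth form near $C$ which vanishes on the balls $B_p$. By Jensen's formula,
$$R\|\nu_r\|\gtrsim\frac1{2\pi}\int_{\partial\D}\tilde u(\varphi(r\xi))\,|d\xi|-\tilde u(\varphi(0)).$$
The integrand is bounded below. By Lemma \ref{trapped}(3), it is at least $cR-O(1)$ on a fixed compact sub-arc of $A$. So $\|\nu_r\|\geq c$ for $r$ close to $1$. Fix a sequence $r_j\to1$ such that $\nu_{r_j}$ converges. Its limit $\nu$ is non-zero.

\smallskip
\noindent{\it Claim.} Let $\alpha\in\mathbb A$, $a\in\Phi_\alpha(D)$ and $\gamma>0$. There is $c>0$ such that, for all continuous functions $0\leq\chi\leq1$,
\begin{equation}\label{claim}
\liminf_{j\to\infty}\frac1{R_j}\langle\tau_{a,r_j},\chi\omega\rangle\geq c\big(\langle\nu,\chi\rangle-\gamma\big).
\end{equation}

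Let $\mu$ be the Beltrami coefficient of $\beta_\alpha:=\Phi_\alpha\circ\varphi$. Let $f$ be a quasiconformal homeomorphism of $\D$ with this coefficient, extended by reflection. Then $\theta:=\beta_\alpha\circ f^{-1}$ is a holomorphic map from $\D$ to $L_\alpha$, and we normalize $f$ so that $\theta(0)=a$. We have $\theta=\phi_a\circ\iota$ with $\iota:\D\to\D$ holomorphic and $\iota(0)=0$. Littlewood's inequality $\sum_{\iota(z)=z'}\log^+(r/|z|)\leq\log^+(r/|z'|)$ gives
\begin{equation}\label{subord}
\langle\tau_{a,r},\chi\omega\rangle\geq\int_\D\log^+\frac r{|f(z)|}\ \beta_\alpha^*(\chi\omega).
\end{equation}

By Lemmas \ref{integral} and \ref{tube}(3), the function $|\mu|/(1-|z|)$ is integrable for the Euclidean area near each point of $A$. We also have
$$\int_{\partial\D}\frac{|d\xi|}{|z-\xi|^2}=\frac{2\pi}{1-|z|^2}.$$
By Fubini's theorem, the Teichm\"uller-Wittich-Belinskii theorem applies to $f$ at almost every $\xi\in A$. At such a point, $(1-|f(z)|)/(1-|z|)$ tends to $|f'(\xi)|>0$ along the radius. Using \eqref{mass}, we find a compact set $E\subset A$ and $c_1>0$ such that
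$$\limsup_{r\to1}\|\nu_r-\nu_r^E\|\leq\gamma\quad\text{and}\quad1-|f(z)|\geq c_1(1-|z|)\ \text{ when } z/|z|\in E.$$
For these $z$, if $|z|\geq1/2$ and $1-|z|\geq2(1-r)/c_1$, then
$$\log^+\frac r{|f(z)|}\geq r-|f(z)|\geq\frac{c_1}2(1-|z|)\geq\frac{c_1}4\log^+\frac r{|z|}.$$
The other values of $|z|$ contribute $O(1/R)$ to the mass of $\nu_r^E$.

When $|z|\to1$ with $z/|z|\in E$, the function $s\circ\varphi$ tends to infinity. If moreover $\varphi(z)\in\Sigma_X$, Lemma \ref{tube}(2) shows that $\chi\circ\beta_\alpha-\chi\circ\beta$ tends to $0$ and that $\beta_\alpha^*\omega\geq\frac12\beta^*\omega$. So \eqref{subord} yields
$$\frac1R\langle\tau_{a,r},\chi\omega\rangle\geq\frac{c_1}8\langle\nu_r^E,\chi\rangle-o(1).$$
This proves the claim.

\smallskip
Now let $T$ be a harmonic current whose support meets $U$. Then this support contains one of the leaves $L_\alpha$. Since $\nu\neq0$, the set $D$ meets the interior of $\Sigma_X$. By Lemma \ref{tube}(1), the claim applies to all points $a$ of an open set of positive measure for $T\wedge g_P$.

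Let $Z$ be a compact set with $(T\wedge\omega)(Z)=0$. Choose continuous functions $0\leq\chi_l\leq1$ decreasing to the indicator function of $Z$. Let $G_l(a)$ be the left-hand side of \eqref{claim} for $\chi=\chi_l$. By (F4) and Fatou's lemma,
$$\int G_l\,d(T\wedge g_P)\lesssim\langle T,\chi_l\,\omega\rangle\to0\quad\text{as}\quad l\to\infty.$$
So $G_l$ decreases to $0$ almost everywhere, in particular at some point $a$ to which the claim applies. Hence $\nu(Z)\leq\gamma$ for every $\gamma>0$. The proposition follows.
\end{proof}

\begin{proposition}\label{unique}
The set $C$ supports exactly one harmonic current $T$ of mass $1$, and the leaves meeting $O$ are equidistributed with respect to $T$. If the closure of every leaf meets $U$, then $T$ is the only harmonic current of mass $1$ on $\P^n$.
\end{proposition}

\begin{proof}
For a leaf meeting $O$, the cluster values in (F2) are supported in $C$, by Lemma \ref{trapped}(1). This gives the existence, and the equidistribution will follow from the uniqueness.

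Suppose that $C$ supports two harmonic currents of mass $1$. By Lemma \ref{lattice}, it supports two mutually singular ones. Their supports meet $U$ by Lemma \ref{meet}, which contradicts Proposition \ref{common}. If the closure of every leaf meets $U$, so does the support of every harmonic current, and the same argument applies on $\P^n$.
\end{proof}

We next produce foliations which satisfy the last hypothesis. We regard $\P^2\subset\P^3\subset\cdots\subset\P^n$ as coordinate subspaces.

\begin{proposition}\label{global}
Let $n\geq3$, $V^0:=(J,0)$, and let $U$ be an open neighborhood of $x_*$. Every neighborhood of $V^0$ contains a non-empty open set of generic fields for which the closure of every leaf meets $U$.
\end{proposition}

\begin{proof}
Say that a field $V$ on $\C^{l+1}$ is {\it good} if its singularities are non-degenerate and the closure of each of its leaves meets $U$. The field $J$ is good by Lemma \ref{arc}.

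Let $V$ be good. At a singular point $p$, write $V(\hat p)=\lambda\hat p$ and let $\lambda_i$ be the eigenvalues of $DV(\hat p)-\lambda$ on $\C^{l+1}/\C\hat p$. Add to $V$ a small field $q(x)x$ with $q$ homogeneous of degree $d-1$. This changes $\lambda$, but neither the foliation nor the $\lambda_i$. So we may assume that $\lambda\neq0$ and that no $\lambda_i/\lambda$ is real, at all singular points. We will show that all generic fields close enough to $V':=(V,0)$ on $\C^{l+1}\times\C$ are good. The proposition then follows by induction on $l$.

Use coordinates $(x,y)\in\C^{l+1}\times\C$ and put $M_\delta:=\{|y|=\delta\|x\|\}\subset\P^{l+1}$. The line joining $p$ to the point $\{x=0\}$ is invariant by $V'$ and meets $M_\delta$ transversally along a circle. Near this circle, the foliation induces a real flow on $M_\delta$. The circle is a periodic orbit with multipliers $e^{-2\pi i\lambda_i/\lambda}$, so it is hyperbolic.

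Hence there is a small ball $N_p\subset\P^l$ around $p$ with the following property. For all fields close to $V'$, the part of $M_\delta$ above $\overline N_p$ contains only one non-empty compact invariant set, which is a periodic orbit. The ball $N_p$ does not depend on $\delta$, because $V'$ is invariant under dilations of $y$. We take these balls disjoint.

Suppose that generic fields $V_j\to V'$ are not good. By (F2), they have harmonic currents $T_j$ whose supports $K_j$ avoid $U$. We may assume that $K_j$ converges to a compact set $K$. This set avoids $U$ and contains the leaf of each of its regular points. As $V$ is good, $K\cap\P^l$ consists of singular points. So for $\delta$ small, and then for $j$ large, the set $K_j\cap\{|y|\leq\delta\|x\|\}$ lies above the union of the $N_p$.

It follows that $K_j\cap M_\delta$ is contained in finitely many periodic orbits. Near $M_\delta$, the set $K_j$ is then contained in finitely many leaves. By Lemma \ref{lattice}, $T_j$ has no mass there, so $K_j\cap M_\delta=\varnothing$. Thus $K_j$ lies in the disjoint union of $\{|y|>\delta\|x\|\}$ and of the parts of $\{|y|<\delta\|x\|\}$ above the $N_p$. This contradicts (F3).
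\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Apply Propositions \ref{unique} and \ref{global} to $V^0=(J,0)$. We get a non-empty open set of generic foliations with a unique harmonic current of mass $1$. By (F2), all leaves are equidistributed. A dense leaf would meet $O$, and would then lie in a small neighborhood of $P$ by Lemma \ref{trapped}(1). So no leaf is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Define a homogeneous map $Q=(Q_0,\ldots,Q_k)$ on $\C^{k+1}$ by
$$Q_0:=z_0^d\quad\text{and}\quad Q_j:=\frac{d\,z_0^{d-1}z_j-z_j^d}{d-1}\quad\text{for}\quad1\leq j\leq k.$$
Consider the $(d-1)^k$ vectors $e=(1,\zeta_1,\ldots,\zeta_k)$ with $\zeta_j^{d-1}=1$. Consider also, for each $1\leq j\leq k$, a vector $e$ on the $z_j$-axis with $z_j^{d-1}=1-d$. These $m$ vectors are pairwise non-proportional. Each of them satisfies $Q(e)=e$, and $DQ(e)$ has rank one. By Euler's identity, $\ker DQ(e)$ is a complement of $\C e$.

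On $\C^{n+1}=(\C^{k+1})^3\times\C^{n-2-3k}$, put
$$V^0(Z_1,Z_2,Z_3,Y):=\big(Q(Z_2),Q(Z_3),Q(Z_1),0\big).$$
Write $Z_i=x_ie+y_i$ with $y_i\in\ker DQ(e)$. Then $Q(Z_i)=x_i^de+O(\|y_i\|^2)$. So $V^0$ is adapted to the plane
$$P_e:=\{Z_1,Z_2,Z_3\in\C e,\ Y=0\}.$$
These $m$ planes are pairwise disjoint, so we can choose pairwise disjoint trapping regions around them. For every generic $V$ close enough to $V^0$, Proposition \ref{unique} applies to each region. It gives the currents $T_1,\ldots,T_m$ and the open sets of equidistributed leaves. As in the previous proof, no leaf is dense.
\end{proof}

\begin{remark}\rm
Lemma \ref{trapped} does not need $V$ to be generic. The fields on $\C^{n+1}$ whose last component vanishes correspond to the polynomial vector fields of degree at most $d$ on $\C^n$. So for $n\geq3$ and $d\geq2$, a non-empty open set of these polynomial vector fields have no dense leaf.
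\end{remark}

\begin{remark}\rm
The condition $n\geq5$ is used only to find disjoint planes, and a different construction would be needed for $n=3$ or $4$. The number $m$ in Theorem \ref{many} is a lower bound: we have not excluded other extremal harmonic currents outside the trapping regions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AD} A.~Alvarez and B.~Deroin, Stabilit\'e structurelle du feuilletage de Jouanolou de degr\'e 2, {\it Publ. Math. IH\'ES} {\bf 141} (2025), 191--247.

\bibitem{BS} B.~Berndtsson and N.~Sibony, The $\overline\partial$-equation on a positive current, {\it Invent. Math.} {\bf 147} (2002), 371--428.

\bibitem{Br} M.~Brunella, Inexistence of invariant measures for generic rational differential equations in the complex domain, {\it Bol. Soc. Mat. Mexicana} {\bf 12} (2006), 43--49.

\bibitem{DK} B.~Deroin and V.~Kleptsyn, Random conformal dynamical systems, {\it Geom. Funct. Anal.} {\bf 17} (2007), 1043--1105.

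\bibitem{DNS1} T.-C.~Dinh, V.-A.~Nguy\^en and N.~Sibony, Heat equation and ergodic theorems for Riemann surface laminations, {\it Math. Ann.} {\bf 354} (2012), 331--376.

\bibitem{DNS2} T.-C.~Dinh, V.-A.~Nguy\^en and N.~Sibony, Entropy for hyperbolic Riemann surface laminations II, in {\it Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014.

\bibitem{DNS3} T.-C.~Dinh, V.-A.~Nguy\^en and N.~Sibony, Unique ergodicity for foliations on compact K\"ahler surfaces, {\it Duke Math. J.} {\bf 171} (2022), 2627--2698.

\bibitem{DS1} T.-C.~Dinh and N.~Sibony, Pull-back of currents by holomorphic maps, {\it Manuscripta Math.} {\bf 123} (2007), 357--371.

\bibitem{DS2} T.-C.~Dinh and N.~Sibony, Unique ergodicity for foliations in $\P^2$ with an invariant curve, {\it Invent. Math.} {\bf 211} (2018), 1--38.

\bibitem{DS3} T.-C.~Dinh and N.~Sibony, Some open problems on holomorphic foliation theory, arXiv:1807.05640.

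\bibitem{DW} T.-C.~Dinh and H.~Wu, Harmonic currents directed by foliations by Riemann surfaces, arXiv:2010.03796.

\bibitem{FS1} J.~E.~Forn\ae ss and N.~Sibony, Harmonic currents of finite energy and laminations, {\it Geom. Funct. Anal.} {\bf 15} (2005), 962--1003.

\bibitem{FS2} J.~E.~Forn\ae ss and N.~Sibony, Unique ergodicity of harmonic currents on singular foliations of $\P^2$, {\it Geom. Funct. Anal.} {\bf 19} (2010), 1334--1377.

\bibitem{Ge} S.~Gehlawat, Structural stability of the Jouanolou foliations in every degree, arXiv:2609.35597.

\bibitem{Gl} A.~Glutsyuk, Hyperbolicity of the leaves of a generic one-dimensional holomorphic foliation on a nonsingular projective algebraic variety, {\it Proc. Steklov Inst. Math.} {\bf 213} (1996), 83--103.

\bibitem{Jo} J.-P.~Jouanolou, {\it \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. {\bf 708}, Springer, 1979.

\bibitem{LV} O.~Lehto and K.~I.~Virtanen, {\it Quasiconformal Mappings in the Plane}, second edition, Springer, 1973.

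\bibitem{LN} A.~Lins Neto, Uniformization and the Poincar\'e metric on the leaves of a foliation by curves, {\it Bol. Soc. Brasil. Mat.} {\bf 31} (2000), 351--366.

\bibitem{LS} A.~Lins Neto and M.~G.~Soares, Algebraic solutions of one-dimensional foliations, {\it J. Differential Geom.} {\bf 43} (1996), 652--673.

\bibitem{LR} F.~Loray and J.~C.~Rebelo, Minimal, rigid foliations by curves on $\C\P^n$, {\it J. Eur. Math. Soc.} {\bf 5} (2003), 147--201.

\bibitem{Ng} V.-A.~Nguy\^en, Singular holomorphic foliations by curves I: integrability of holonomy cocycle in dimension 2, {\it Invent. Math.} {\bf 212} (2018), 531--618.

\end{thebibliography}

\end{document}
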